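\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The critical dimension in the fractional one-phase problem]{The critical dimension in the one-phase problem for the fractional Laplacian with $s$ close to $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the one-phase problem associated with $(-\Delta)^s$, with $s$ close to $1$, we prove that seven is the first dimension in which minimizers have singular free boundaries. Up to dimension six, stable cones and entire stable solutions are flat; this settles a conjecture of Fern\'andez-Real and Ros-Oton in that range of $s$. In dimension seven the axially symmetric cone is a minimizer.
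\end{abstract}
\maketitle

\section{Introduction}

De Silva and Roquejoffre \cite{DR} proved that flat free boundaries are $C^{1,\alpha}$ in the one-phase problem for the half Laplacian. They expected that, as for minimal surfaces, singularities occur without flatness. We determine the exact dimension in which this happens for the operator $L=(-\Delta)^s$, when $s$ is close to $1$.

For a continuous function $u\ge0$ on $\R^n$ let $\Omega(u)=\{u>0\}$, $F(u)=\p\Omega(u)$ and $d=\dist(\cdot,\{u=0\})$. The problem is
\begin{equation}\label{FB}
\begin{cases} Lu=0 & \text{in }\Omega(u),\\ u/d^s=1 & \text{on }F(u).\end{cases}
\end{equation}
If $K(y)=c_{n,s}|y|^{-n-2s}$ is the kernel of $L$, the corresponding energy is
$$J(u,D)=\frac12\iint_{\R^{2n}\setminus (D^c)^2}K(x-y)(u(x)-u(y))^2\,dx\,dy+\Gamma(1+s)^2\,|\Omega(u)\cap D|,$$
see \cite{CRS,FR}. We call $u$ a \emph{classical solution} in an open set $G$ if $u(1+|x|)^{-n-2s}$ is integrable and, locally in $G$, the set $\Omega(u)$ is one side of a $C^{1,\alpha}$ graph, $u/d^s$ is continuous up to $F(u)$, and \eqref{FB} holds. As in \cite{FR}, $u$ is \emph{stable} in $G$ if for every $Z\in C_c^\infty(G;\R^n)$ the energy of $u(x+tZ(x))$ has zero first derivative and nonnegative second derivative at $t=0$.

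\begin{thm}\label{T1}
There is $s_0<1$ such that the following holds for $s_0<s<1$ and $3\le n\le6$. Let $u$ be a stable classical solution of \eqref{FB} in $G$, whose free boundary is nonempty and $C^{2,\alpha}$ in $G$. Assume that either $G=\R^n$, or $G=\R^n\setminus\{0\}$ and $u$ is homogeneous of degree $s$. Then $u=(x\cdot e-c)_+^s$ for a unit vector $e$ and a constant $c$.
\end{thm}

For each $s$ there is exactly one $\vartheta_s>0$ such that $\{|x_7|<\vartheta_s|x'|\}\subset\R^6\times\R$ is the positivity set of a solution $U_s$ which is homogeneous of degree $s$, see \cite{FR}.

\begin{thm}\label{T2}
If $s$ is close enough to $1$, then $U_s$ minimizes $J$ in every ball of $\R^7$.
\end{thm}

\begin{cor}\label{C}
Let $s$ be close enough to $1$ and let $u$ minimize $J$ in $B_1\subset\R^n$. If $n\le6$, then $F(u)\cap B_1$ is a $C^{1,\alpha}$ hypersurface. If $n\ge7$, this is true outside a closed set of Hausdorff dimension at most $n-7$, and this bound is attained.
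\end{cor}

The study of minimizers of $J$ was begun by Caffarelli, Roquejoffre and Sire \cite{CRS}, and the theorem of \cite{DR} was extended to all $s$ in \cite{DSS}. By \cite{DS,EKPSS}, the singular set has dimension at most $n-n_s^*$, where $n_s^*$ is the first dimension containing a non-flat minimizing cone, and $n_s^*\ge3$. Fern\'andez-Real and Ros-Oton \cite{FR} showed that stable cones are flat if $n=2$, or if $n\le5$ and the cone is axially symmetric. They conjectured that all stable cones are flat for $n\le6$ and $0<s<1$. Theorem \ref{T1} proves this for $s$ near $1$, and Theorem \ref{T2} shows that six is optimal. To our knowledge $n^*_s$ had not been determined for any $s<1$. Our $s_0$ comes from compactness and is not explicit. In particular we do not reach the value $s=1/2$ of \cite{DR}.

The limit $s=1$ is the Bernoulli problem
\begin{equation}\label{AC}
\Delta V=0\ \text{ in }\Omega(V),\qquad |\nabla V|=1\ \text{ on }F(V).
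\end{equation}
Here classical means that $\Omega(V)$ is locally one side of a smooth graph. We put $\nu=\nabla V$ and $H=-V_{\nu\nu}$ on $F(V)$. Stability means $\int_{\Omega(V)}|\nabla\phi|^2\ge\int_{F(V)}H\phi^2$ for all test functions $\phi$. The one-dimensional profiles are
$$P_h(x)=(x_n)_++(-x_n-h)_+,\qquad 0\le h\le\infty .$$
We use the following classification.

\begin{thmA}
Let $3\le n\le 6$. Let $V$ be a nonconstant stable classical solution of \eqref{AC} in $\R^n$, or a $1$-homogeneous one in $\R^n\setminus\{0\}$. Then $V=P_h$ with $h>0$, up to a rigid motion.
\end{thmA}

For cones this is proved in \cite{CJK} ($n=3$), \cite{JS} ($n=4$) and \cite{OAI} ($n=5,6$); see \cite[Theorem 3]{F} for the form used here. For entire solutions it is proved in \cite{CFFS} ($n=3$), \cite{FS} ($n=4$) and \cite[Corollary 1.2]{LZ} ($n=5,6$). Several of these are recent preprints. Our proof in dimension $n$ uses Theorem A only in dimension $n$. Theorem \ref{T2} does not use it, and rests instead on the singular minimizer of De Silva and Jerison \cite{DJ}.

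The closest earlier results concern nonlocal minimal surfaces with parameter near $1$. Minimizers were treated by Caffarelli and Valdinoci \cite{CV}, and stable surfaces in \cite{CCS,CDSV} and, up to the optimal dimension, in \cite{DSTV}. Novaga and Paolini showed that the Simons cone is minimizing in that regime (see the account in \cite{P}). From \cite{DDW,CDSV} we take the idea that a vanishing nonlocal interaction survives in the limit when two sheets collapse.

Collapse is also the reason why Theorem \ref{T1} does not follow from Theorem A by compactness. Stable solutions have no a priori density bound for the zero set. A zero set which is exponentially thin in $\delta=1-s$ can destroy the free boundary condition in the limit. Moreover $P_0=|x_n|$ is a limit of stable solutions of \eqref{AC} in every dimension, and Theorem A says nothing about solutions close to it.

Our strategy is as follows. We write stability as an inequality for $\nabla u$ with the explicit kernel $K$. This inequality shows that most of the zero set is thicker than $\delta^2$, which is enough to preserve the free boundary condition. Theorem A then implies that at every point and scale a stable solution is close to some $P_h$. Suppose it is close to $|x\cdot e|$ at all large scales. A computation in the spirit of \cite{ACF} bounds the mean width of the zero set from above by an explicit multiple of $\delta$. Stability bounds it from below by another explicit multiple of $\delta$. The two bounds are incompatible for $n\le6$ and compatible for $n=7$, so the critical dimension appears a second time, independently of Theorem A. Finally, near a single smooth sheet we linearize by compactness, following the scheme of \cite{D,DR}. Our barriers are M\"obius transforms of the reference solution. They require no Schauder estimates uniform in $s$, and they serve for the half-space and for the cone $U_s$ alike.

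Section 2 contains definitions and basic lemmas, and Section 3 the linearization. In Section 4 we classify limits of stable solutions, and in Section 5 we exclude two sheets. Theorem \ref{T1} is proved in Section 6, and Theorem \ref{T2} and Corollary \ref{C} in Section 7. The Appendix contains the proofs of two statements in which $s$ is fixed.

\section{Definitions and basic lemmas}

Throughout, $\delta=1-s$ is small. Except in the Appendix, constants do not depend on $s$. A sequence $u_k$ always comes with exponents $s=s_k\to1$. We omit the index from $s,\delta,K,L$, and pass to subsequences without comment. We write $v=u^{1/s}$, and a \emph{rescaling} is $v(x_0+Rx)/R$. Recall that as $s\to1$,
\begin{equation}\label{ker}
\frac12\int_{B_r}K(y)\,y\otimes y\,dy\to I,\qquad \frac{K(y)}\delta\to K_1(y)=\frac{4}{|B_1|}|y|^{-n-2},
\end{equation}
and that $\int_{\R^{n-1}}K_1(y',t)\,dy'=2|t|^{-3}$. Set
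\begin{align*}
A_u(x,y)&=|\nabla u(x)||\nabla u(y)|-\nabla u(x)\cdot\nabla u(y)\ge0,\\
\cE(u,\eta)&=\iint K(x-y)\,\eta(x)\eta(y)A_u(x,y)\,dx\,dy.
\end{align*}

\begin{defn}
A \emph{global solution} is a classical solution in $G$ with $F(u)\neq\emptyset$, where either $G=\R^n$, or $G=\R^n\setminus\{z\}$ and $u$ is a cone, that is, $s$-homogeneous about the vertex $z$. The class $\cS_s$ consists of the global solutions such that, for all $0\le\eta\in C_c^\infty(G)$,
\begin{equation}\label{S}
\cE(u,\eta)\le\frac12\iint K(x-y)(\eta(x)-\eta(y))^2\,\nabla u(x)\cdot\nabla u(y)\,dx\,dy .
\end{equation}
\end{defn}

This is a nonlocal form of the Sternberg--Zumbrun inequality \cite{SZ}. The next statement is proved in the Appendix.

\begin{prop}\label{stab}
A global solution belongs to $\cS_s$ if it is stable and has $C^{2,\alpha}$ free boundary in $G$, or if it minimizes $J$ in every ball.
\end{prop}

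\begin{lem}\label{int}
Let $u$ be a global solution. In $\Omega(u)$ we have
$$v\le Cd,\qquad |D^jv|\le C_j\,v\,d^{-j},\qquad |\Delta v|\le C\delta/d,$$
and Harnack's inequality holds in $B_{d(x)/2}(x)$. If $v_k\to|x_n|$ locally uniformly, then $\delta^{-1}v_k\Delta v_k\to-1$ in $\{x_n\ne0\}$.
\end{lem}

\begin{proof}
Rescale so that the point is $0$ and $d(0)=1$. The Poisson formula reads
$$u(y)=(1-|y|^2)^s\int_{|\xi|>1}|\xi-y|^{-n}\,d\mu(\xi),\qquad d\mu=p_s(|\xi|^2-1)^{-s}u(\xi)\,d\xi,$$
where $p_s/\delta$ has a positive limit. It gives Harnack's inequality, the derivative bounds, and $u(y)\ge2^{-n}(1-|y|^2)^su(0)$. The free boundary condition at a point of $\p B_1$ then gives $u(0)\le2^n$.

If that point is the vertex of a cone, then $\Omega(u)$ contains a half-space. The Poisson integral for the half-space diverges for nonzero $s$-homogeneous data, so $\Omega(u)$ equals the half-space. The bound then follows by continuity from nearby points.

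Differentiating the Poisson formula we get
\begin{equation}\label{lap}
\Delta u(0)=2n\delta\,u(0)-2n\,p_s\int_{|\xi|>1}(|\xi|^2-1)^\delta|\xi|^{-n-2}u(\xi)\,d\xi .
\end{equation}
Since $\Delta v=s^{-1}v^\delta\Delta u+\delta|\nabla v|^2/v$, the bound for $\Delta v$ follows. By \eqref{lap}, applied in small balls, the limit of $\Delta u_k/\delta$ depends only on the limit of $u_k$. If the latter is $|x_n|$, we may compute with $|x_n|^{2s-1}$, which is $s$-harmonic in $\{x_n\neq0\}$. Hence $\Delta u_k/\delta\to-2/|x_n|$ and $\Delta v_k/\delta\to-1/|x_n|$.
\end{proof}

In particular the functions $v$ are uniformly Lipschitz. If $v_k\to V$, the convergence is smooth in $\Omega(V)$, and $V$ is harmonic there.

\begin{defn}
Let $w\ge0$ be continuous, and let $\varphi\in C^2$ range over functions with $\varphi(x_0)=0$, $\nabla\varphi(x_0)\ne0$, where $x_0\in F(w)\cap G$. We call $w$ a \emph{subsolution} in $G$ if $Lw\le0$ in $\Omega(w)\cap G$ in the viscosity sense, and $|\nabla\varphi(x_0)|\ge1$ whenever $w\le\varphi_+^s$ near $x_0$. \emph{Supersolutions} are defined by reversing the three inequalities.
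\end{defn}

The next lemma makes an $s$-harmonic barrier strict without changing its free boundary condition.

\begin{lem}\label{strict}
Let $0<\eps_k\le1$ and $x_k\to0$. Let $b_k\ge0$ be $s$-harmonic near $x_k$, and let $b_k\to b$ uniformly in $B_r$, where $b(y)=\beta(y_n)_++o(|y|)$ and $\beta>0$. For one choice of sign, assume that $\pm(b_k-w_k)\ge\eps_kb_k^2$ in $B_r$, with equality at $x_k$, and that
\begin{equation}\label{far}
\int_{B_r^c}\frac{b_k(y)\,dy}{|x_k-y|^{n+2s}}\le C,\qquad \pm\int_{B_r^c}\frac{(w_k-b_k)(y)\,dy}{|x_k-y|^{n+2s}}\le C\eps_k .
\end{equation}
Then $\pm Lw_k(x_k)>0$ for large $k$.
\end{lem}

\begin{proof}
Let $g=\pm(b_k-w_k)-2\eps_kb_k(x_k)b_k$. Then $g-g(x_k)\ge\eps_k(b_k-b_k(x_k))^2$ in $B_r$. Therefore
$$\pm Lw_k(x_k)=-Lg(x_k)\ge c_{n,s}\,\eps_k\Big(\int_{B_r}\frac{(b_k(y)-b_k(x_k))^2}{|x_k-y|^{n+2s}}\,dy-C\Big).$$
The integral tends to infinity by Fatou's lemma, as $\int_{B_r}b^2|y|^{-n-2}=\infty$.
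\end{proof}

We write $\limsup^*$ and $\liminf_*$ for the half-relaxed limits, taken along all sequences $x_k\to x$.

\begin{lem}\label{visc}
Let $0\le w_k\le C(1+|x|)^s$ and $x_0\in G$. Let $\varphi\in C^2$ satisfy $\varphi(x_0)=0$ and $\nabla\varphi(x_0)\neq0$.
\begin{enumerate}
\item Let $w_k$ be subsolutions in $G$, $\overline w=\limsup^*w_k$, and let $\Gamma$ be the set of cluster points of sequences $x_k\in\Omega(w_k)$. Then $\overline w$ is subharmonic in $G$. If $x_0\in\Gamma$ and $\overline w\le\varphi$ on $\Gamma$ near $x_0$, then $|\nabla\varphi(x_0)|\ge1$.
\item Let $w_k$ be supersolutions in $G$ and $\underline w=\liminf_*w_k$. Then $\underline w$ is superharmonic in $G\cap\{\underline w>0\}$. If $\underline w(x_0)=0$ and $\underline w\ge\varphi$ near $x_0$, then $|\nabla\varphi(x_0)|\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
The interior statements follow from \eqref{ker} by the usual stability argument for viscosity solutions. In (1), suppose that $x_0=0$ and $\nabla\varphi(0)=\alpha e_n$ with $0<\alpha<\beta<1$. The function
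$$b(x)=\big(\beta(x_n+M|x|^2)\big)_+^s\,|e_n+Mx|^{-n}$$
is a multiple of a Kelvin transform of a half-space solution, so it is $s$-harmonic where it is positive. Near $0$ we have $b-b^2=(\Psi_k)_+^s$, where
$$\Psi_k=\beta(x_n+M|x|^2)\big(|e_n+Mx|^{-n}(1-b)\big)^{1/s}\to\Psi .$$
For $M$ large and $r$ small, $\Psi$ is strictly increasing in $x_n$ in $B_{2r}$, and $\Psi>\varphi$ on $\{\varphi\ge0\}\cap\overline B_r\setminus\{0\}$. Hence there are $t_k\to0$ such that $w_k^{1/s}\le\Psi_k(\cdot+t_ke_n)$ on $\overline{\Omega(w_k)}\cap\overline B_r$, with equality at points $x_k\to0$. If $w_k(x_k)=0$, this contradicts the free boundary condition, since $\beta<1$. If $w_k(x_k)>0$, it contradicts Lemma \ref{strict} with $\eps_k=1$.

For (2) take $\alpha>\beta>1$, take $-M$ large, and use $b+b^2$.
\end{proof}

\section{The linearized problem}

Let $V_+$ be a classical solution of \eqref{AC} in $G$. Let $\Omega=\{V>0\}$, and assume that $V<0$ outside $\overline\Omega$. The linearization of \eqref{AC} is
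\begin{equation}\label{lin}
\Delta\psi=0\ \text{ in }\Omega,\qquad \p_\nu\psi+H\psi=0\ \text{ on }\p\Omega .
\end{equation}
An upper semicontinuous $\psi$ on $\overline\Omega\cap G$ is a \emph{subsolution} of \eqref{lin} if every $\phi\in C^2$ touching it from above at $x_0$ satisfies $\Delta\phi(x_0)\ge0$ when $x_0\in\Omega$, and $(\p_\nu\phi+H\phi)(x_0)\ge0$ when $x_0\in\p\Omega$. Supersolutions are the negatives of subsolutions.

Let $U_k=(V_k)_+^s\le C(1+|x|)^s$ be classical solutions of \eqref{FB} in $G$ with smooth free boundaries. Assume that $V_k\to V$ locally uniformly, and in $C^1$ near each point of $\overline\Omega\cap G$. Let $\eps_k\to0$, and let $\omega>0$ be continuous in $G$, with
\begin{equation}\label{om}
\int_{\R^n}\omega\,|V_k|^{-\delta}(1+|y|)^{-n-2s}dy\le C .
\end{equation}

\begin{prop}\label{linear}
Let $\psi_k=(w_k^{1/s}-V_k)/\eps_k$.
\begin{enumerate}
\item Let $w_k$ be subsolutions in $G$, with $w_k\le(V_k+\eps_k\omega)_+^s$ in $\R^n$. Then $\overline\psi=\limsup^*\psi_k|_{\overline{\Omega(w_k)}}$ is a subsolution of \eqref{lin}.
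\item Let $w_k$ be supersolutions in $G$, with $w_k\ge(V_k-\eps_k\omega)_+^s$ in $\R^n$. Then $\underline\psi=\liminf_*\psi_k$ is a supersolution of \eqref{lin}.
\end{enumerate}
\end{prop}

\begin{proof}
We prove (1); for (2) all signs are reversed. Cluster points in $G$ of the sets $\Omega(w_k)$ lie in $\overline\Omega$. From \eqref{om} and $|(a+b)_+^s-a_+^s|\le3|b||a|^{-\delta}$ we get
\begin{equation}\label{tail}
\int(w_k-U_k)_+(1+|y|)^{-n-2s}dy\le C\eps_k .
\end{equation}
In $\Omega$, $\overline\psi$ is also the upper limit of the $s$-subharmonic functions $(w_k-U_k)/\eps_k$. By \eqref{ker} and \eqref{tail} it satisfies the interior condition.

Suppose that $\phi$ touches $\overline\psi$ from above at a boundary point, where $\p_\nu\phi+H\phi<\beta<0$. Choose coordinates in which this point is $0$ and $\nu=e_n$.

\smallskip
\textbf{Step 1.} We replace $\phi$ by a function generated by a conformal vector field. Let
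$$Z=\phi(0)e_n+Rx+M(|x|^2e_n-2x_nx),$$
with $R$ an antisymmetric matrix, and let
$$\chi=Z\cdot\nabla V+\Big(\beta+\frac{n-2}{2n}\dv Z-V_+\Big)V .$$
Then $\chi(0)=\phi(0)$ and $\p_n\chi(0)=\beta-H\phi(0)>\p_n\phi(0)$. Choose $R$ so that the tangential derivatives of $\chi$ and $\phi$ agree at $0$. On $\overline\Omega$ we obtain
$$\chi-\phi\ge cx_n+M(|x|^2-nx_n^2)-C|x|^2-C_M|x|^3,$$
with $c,C>0$ independent of $M$. Also $x_n\ge-C|x|^2$ on $\overline\Omega$. Taking $M$ large and then $r$ small, we get $\chi>\phi$ on $\overline\Omega\cap\overline B_r\setminus\{0\}$, and $\beta+\frac12\dv Z<\beta/2$ in $B_{r}$.

\smallskip
\textbf{Step 2.} For $|t|\le1$ let $\Theta$ be the flow of $Z+te_n$ at time $\eps_k$. It is a M\"obius map. With $j=|\det D\Theta|^{1/n}$ we have $|\Theta x-\Theta y|^2=j(x)j(y)|x-y|^2$. By conformal covariance of $L$, the function
$$b_{k,t}=(1+\eps_k\beta)\,j^{\frac{n-2s}2}\,U_k\circ\Theta$$
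is $s$-harmonic in $B_r$ where it is positive. On its free boundary in $B_r$, its quotient by the $s$-th power of the distance is
\begin{equation}\label{slope}
(1+\eps_k\beta)j^{n/2}=1+\eps_k\big(\beta+\tfrac12\dv Z\big)+O(\eps_k^2)<1 .
\end{equation}
For $x\in B_{r/2}$, a change of variables gives
$$\int_{B_r^c}\frac{b_{k,t}(y)\,dy}{|x-y|^{n+2s}}=j(x)^{\frac{n+2s}2}\int_{\Theta(B_r)^c}\frac{U_k(y)\,dy}{|\Theta x-y|^{n+2s}}=\int_{B_r^c}\frac{U_k(y)\,dy}{|x-y|^{n+2s}}+O(\eps_k).$$
Together with \eqref{tail}, this yields \eqref{far}.

\smallskip
\textbf{Step 3.} In $\overline B_r$ we have $b_{k,t}-\eps_kb_{k,t}^2=(\Psi_{k,t})_+^s$, where
$$\Psi_{k,t}=\big[(1+\eps_k\beta)j^{\frac{n-2s}2}(1-\eps_kb_{k,t})\big]^{1/s}\,V_k\circ\Theta .$$
By the $C^1$ convergence, $(\Psi_{k,t}-V_k)/\eps_k\to\chi+t\,\p_nV$ uniformly in $x$ and $t$. Since $\p_nV>0$, Step 1 gives $t_k\to0$ such that $w_k^{1/s}\le\Psi_{k,t_k}$ on $\overline{\Omega(w_k)}\cap\overline B_r$, with equality at points $x_k\to0$. If $w_k(x_k)=0$ this contradicts \eqref{slope}. Otherwise it contradicts Lemma \ref{strict}.
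\end{proof}

\section{Limits of stable solutions}

In Sections 4--6 we assume $3\le n\le6$. The goal of this section is the following statement.

\begin{prop}\label{limits}
As $s\to1$, $\sup_{\Omega(u)}\big||\nabla v|-1\big|\to0$ uniformly for $u\in\cS_s$. If $u_k\in\cS_s$ and $0\in F(u_k)$, then a subsequence of $v_k$ converges to a rotation of some $P_h$, $0\le h\le\infty$. The closures of the positivity sets converge locally in the Hausdorff sense.
\end{prop}

\begin{lem}\label{grad}
The number $M=\limsup_{s\to1}\sup_{u\in\cS_s}\|\nabla v\|_\infty$ is at most $1$.
\end{lem}

\begin{proof}
Choose $u_k$, rescaled so that $d_k(0)=1$ and $|\nabla v_k(0)|\to M$. The limit $V$ has $V(0)>0$ by Lemma \ref{int}, and $|\nabla V|\le M$ with equality at $0$. So $V$ is affine on the component of $\Omega(V)$ containing $0$, and this component is a half-space. Apply Lemma \ref{visc}(2) at a point of its boundary which is not a limit of vertices.
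\end{proof}

\begin{lem}\label{split}
Let $f\ge0$ be continuous in $B_2$, and smooth with $|\nabla f|\ge1/2$ in $\Omega(f)$. Assume $|f-P_h|\le\eps\le1/20$. Then $\Omega(f)\cap B_1$ is a disjoint union of open sets
$$\Omega^+\subset\{x_n\ge-3\eps\},\qquad \Omega^-\subset\{x_n\le-h+3\eps\}.$$
Each point of $\Omega^+$ is joined in $\Omega(f)$ to $\{x_n>\eps\}$, and each point of $\Omega^-$ to $\{x_n<-h-\eps\}$.
\end{lem}

\begin{proof}
Follow the flow of $\nabla f/|\nabla f|^2$ until $f\ge2\eps$. This moves points continuously, and by at most $4\eps$. The set $\{f\ge2\eps\}$ lies in $\{x_n\ge\eps\}\cup\{x_n\le-h-\eps\}$. Define $\Omega^\pm$ according to the part in which the endpoint lies.
\end{proof}

Consider sequences $u_k\in\cS_s$ with $\dist(0,F(u_k))$ bounded and $v_k\to V$. We assume that either the vertices, if any, tend to infinity, or they all equal $0$. We put $G=\R^n$ and $G=\R^n\setminus\{0\}$, respectively. Let $\eps_0\le1/100$ be a dimensional constant, to be fixed in Lemma \ref{reg}. We call the sequence \emph{regular} if for each compact set $E\subset G$ there is $\rho>0$ such that, for large $k$,
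\begin{equation}\label{N}
|\nabla v_k|\ge1-\eps_0\quad\text{in }E\cap\{0<v_k<\rho\}.
\end{equation}

Following the gradient flow, we then find $\sup_{B_r(x)}v_k\ge r/2$ for $x\in\overline{\Omega(u_k)}$ and small $r$, locally uniformly in $G$. So $V\not\equiv0$, $V$ has the same nondegeneracy, and the set $\Gamma$ of Lemma \ref{visc} equals $\overline{\Omega(V)}$ in $G$. By a diagonal argument, a blow-up of $V$ at a point of $F(V)\cap G$ is again the limit of a regular sequence.

\begin{lem}\label{flux}
Let $u_k$ be regular, $0\le\zeta\in C_c^\infty(G)$, and $I_k(t)=\int_{\{v_k=t\}}\zeta|\nabla v_k|$. For $0<t\le\theta<\rho$,
\begin{equation}\label{gron}
I_k(t)\le(\theta/t)^{C\delta}\big(I_k(\theta)+C_\zeta\,|\{0<v_k<\theta\}\cap\supp\zeta|\big).
\end{equation}
Moreover, for $0\le\eta\in C_c^\infty(G)$,
\begin{equation}\label{en}
\limsup_{k\to\infty}\cE(u_k,\eta)\le\int|\nabla V|^2|\nabla\eta|^2 .
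\end{equation}
\end{lem}

\begin{proof}
We have
$$I_k(\theta)-I_k(t)=\int_{\{t<v_k<\theta\}}(\zeta\Delta v_k+\nabla\zeta\cdot\nabla v_k).$$
By Lemma \ref{int} and \eqref{N}, $|\Delta v_k|\le C\delta|\nabla v_k|^2/v_k$ on this set. By the coarea formula, the first term is bounded by $C\delta\int_t^\theta I_k(\tau)\,d\tau/\tau$. Gronwall's lemma gives \eqref{gron}.

For fixed $\theta$ the numbers $I_k(\theta)$ are bounded, by the divergence theorem in $\{v_k>\theta\}$. Hence
$$\int_{\{v_k<t\}}\zeta|\nabla u_k|^2=s^2\int_0^t\tau^{-2\delta}I_k(\tau)\,d\tau\le Ct^{1/2},$$
and so $\nabla u_k\to\nabla V$ in $L^2_{loc}(G)$.

Now take $\zeta=1$ near $\supp\eta$, and write $u_k=\zeta u_k+(1-\zeta)u_k$ on the right of \eqref{S}. The term with two factors $(1-\zeta)u_k$ vanishes. The mixed terms are $O(\delta)$ after an integration by parts. The remaining term is at most
$$\int|\nabla(\zeta u_k)(x)|^2\Big(\frac12\int K(x-y)(\eta(x)-\eta(y))^2dy\Big)dx,$$
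and the bracket tends uniformly to $|\nabla\eta(x)|^2$.
\end{proof}

We now show that collapsing sheets keep their slope.

\begin{lem}\label{keep}
If $V=\alpha(x_n)_++\beta(x_n)_-$ is the limit of a regular sequence with $G=\R^n$, and $\alpha>0$, then $\alpha=1$.
\end{lem}

\begin{proof}
By Lemma \ref{grad}, $\alpha,\beta\le1$. If $\beta=0$, apply Lemma \ref{visc}(1). Otherwise $\alpha,\beta\ge1-\eps_0$, and it suffices to show that $\alpha+\beta\ge2$. Fix $0\le\zeta\in C_c^\infty(B_{1/2})$ and $\eps>0$. Put $\tau=\delta^2$ and
$$E_k=\{x\in B_{1/2}:\ \tau\le v_k\le2\tau,\ |\nabla v_k|\le1-\eps\}.$$

We claim that there are $M,c>0$ such that, for large $k$ and all $z\in E_k$,
\begin{equation}\label{cost}
\iint_{B_{M\tau}(z)^2}K(x-y)A_{u_k}(x,y)\ge c\,\delta\,\tau^{n-2}.
\end{equation}
Otherwise we rescale by $\tau$ about suitable points of $E_k$. By \eqref{N} these lie within $4\tau$ of $F(u_k)$, so we obtain a regular sequence. Its limit $W$ has $W(0)\ge1$ and $|\nabla W(0)|\le1-\eps$. The integral in \eqref{cost} scales like $\tau^{n-2}$, so \eqref{ker} and Fatou's lemma give $A_W=0$ almost everywhere. Then $\nabla W$ has a constant direction $e$, and $W=\alpha'(x\cdot e+c')_+$ with $0<\alpha'\le1-\eps$. This contradicts the case $\beta=0$, and the claim follows.

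By \eqref{en} and \eqref{cost}, a disjoint family of balls $B_{M\tau}(z)$ with $z\in E_k$ has at most $C\delta^{-1}\tau^{2-n}$ members. Thus $|E_k|\le C\tau^2/\delta=o(\tau)$.

By Lemma \ref{split}, each vertical line meeting $B_{1/2}$ contains a zero of $v_k$ at height $o(1)$. For $\tau\le t\le2\tau$ it therefore meets $\{v_k=t\}$ at least twice, at height $o(1)$. With $a=\int\zeta(x',0)\,dx'$, the coarea formula gives
$$\frac1\tau\int_\tau^{2\tau}I_k\ge\frac{1-\eps}\tau\int_{\{\tau<v_k<2\tau\}}\zeta|\nabla v_k|-\frac{C|E_k|}\tau\ge2(1-\eps)a-o(1).$$
On the other hand, $(\theta/\tau)^{C\delta}\to1$. So by \eqref{gron} the left side is at most $(\alpha+\beta)a+C\theta+o(1)$. Let $k\to\infty$, and then $\theta,\eps\to0$.
\end{proof}

\begin{lem}\label{reg}
If $\eps_0$ is small, the limit of a regular sequence is $P_h$, $0\le h\le\infty$, up to a rigid motion.
\end{lem}

\begin{proof}
\textbf{Step 1.} Let $f\ge0$ be Lipschitz on $\R^n$, with $0\in F(f)$. Suppose that $f$ is harmonic and $1-\eps_0\le|\nabla f|\le1$ in $\Omega(f)$. If $\eps_0=0$, then $f$ is affine on each component of $\Omega(f)$, so the components are half-spaces and $f$ is a rotation of some $P_h$. These functions are nondegenerate. By compactness, given $\eps>0$ we can therefore fix $\eps_0$ so that every such $f$ is within $\eps/2$ of a rotation of some $P_h$ in $B_2$.

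This applies to the blow-ups of $V$ at any $x_0\in F(V)\cap G$. By Lemma \ref{split}, in a small ball about $x_0$ we have $V=V^++V^-$, where $V^\pm=V\mathbf 1_{\Omega^\pm}$. Each of the two pieces whose free boundary contains $x_0$ is $C\eps$-flat in this ball.

\smallskip
\textbf{Step 2.} We show that each piece is a viscosity solution of \eqref{AC}. It is a supersolution because $|\nabla V|\le1$. Suppose that $\varphi_+$ touches $V^+$ from above at $y\in F(V^+)$, with $\nabla\varphi(y)=\alpha_0e_n$ and $0<\alpha_0<1$.

A nonnegative Lipschitz function which is harmonic where positive and vanishes in $\{x_n<0\}$ equals $\alpha(x_n)_++o(|x|)$ at the origin \cite[Lemma 11.17]{CS}. So two successive blow-ups at $y$ turn $V^+$ into $\alpha(x_n)_+$ with $\alpha\le\alpha_0$, and $\alpha>0$ by nondegeneracy. The other piece now vanishes in $\{x_n>0\}$, and a third blow-up turns it into $\beta(x_n)_-$. This contradicts Lemma \ref{keep}.

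We take $\eps$ so small that De Silva's theorem \cite{D} applies. With the standard higher regularity, it shows that each piece is a classical solution near $x_0$.

\smallskip
\textbf{Step 3.} Suppose that two pieces touch at some $x_0$. Locally they are $\{x_n>f^+\}$ and $\{x_n<f^-\}$, with $f^+\ge f^-$ and $\nabla f^\pm=0$ at $x_0$. Their curvatures satisfy $H^\pm\ge0$, because $|\nabla V|\le1$. At $x_0$ we have $H^++H^-=-\Delta(f^+-f^-)\le0$, so both vanish. Hopf's lemma for the superharmonic function $1-|\nabla V|^2$ shows that $V$ is affine on both sides. Hence $V=P_0$ up to a rigid motion.

Otherwise $V$ is a classical solution in $G$. Let $q=|\nabla V|$ and $N=\nabla V/q$. Since $A_V=\frac12q(x)q(y)|N(x)-N(y)|^2$, smooth convergence in $\Omega(V)$, \eqref{ker} and \eqref{en} give
$$\int\eta^2q^2|\nabla N|^2\le\int q^2|\nabla\eta|^2 .$$
We have $\Delta q=q|\nabla N|^2$ in $\{q>0\}$, and $\p_\nu q=-H$ on $F(V)$. After an integration by parts, the last inequality is the stability inequality for $\phi=\eta q$. The critical set of $V$ in $\Omega(V)$ has zero capacity and does not approach $F(V)\cap G$. So $V$ is stable, and Theorem A applies.
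\end{proof}

\begin{proof}[Proof of Proposition \ref{limits}]
Suppose that for some $\eps\le\eps_0$ the sets
$$E_k=\{x\in\Omega(u_k):|\nabla v_k|\le1-\eps\}$$
are nonempty. By \eqref{FB} and Lemma \ref{int}, $|\nabla v_k|$ tends to $1$ at each free boundary point other than a vertex. So $E_k$ is closed in the domain of $u_k$.

If $u_k$ is entire, there is $x_k\in E_k$ such that $d_k\ge d_k(x_k)/2$ on $E_k\cap B_{kd_k(x_k)}(x_k)$. Indeed, otherwise iteration produces points of $E_k$ converging to $F(u_k)$. Rescale so that $x_k=0$ and $d_k(0)=1$. Then $|\nabla v_k|>1-\eps$ in $B_k\cap\{0<d_k<1/2\}$, and so $v_k\ge cd_k$ there by Lemma \ref{int}. By Harnack's inequality, $v_k\ge c_R$ in $B_R\cap\{d_k\ge1/2\}$. Hence the sequence is regular. Its limit has $V(0)>0$ and $|\nabla V(0)|\le1-\eps$, contrary to Lemma \ref{reg}.

If $u_k$ is a cone with vertex $0$, let $x_k$ minimize $d_k(x)/|x|$ on $E_k$. If the minima tend to zero, we rescale about $x_k$ and argue as before. If not, the same estimates show that $u_k$ itself is regular. Taking $|x_k|=1$ we reach the same contradiction.

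With Lemma \ref{grad} this proves the first statement. It follows that every sequence with $0\in F(u_k)$ is regular, after a bounded translation if the vertices stay bounded. The other statements follow from Lemma \ref{reg} and nondegeneracy.
\end{proof}

\section{Two sheets are unstable}

\begin{prop}\label{two}
There is no sequence $u_k\in\cS_s$, with $0\in F(u_k)$ and with vertex $0$ in the case of cones, such that for every choice of $R_k\ge1$ all limits of $v_k(R_kx)/R_k$ have the form $|x\cdot e|$.
\end{prop}

Assume that $u_k$ is such a sequence. Let $\sigma_j=|\Sph^j|$ and
$$m_k(t)=\mathcal H^{n-1}\big(\{\xi\in\Sph^{n-1}:u_k(e^t\xi)=0\}\big).$$
We estimate the mean of $m_k$ from both sides. In this section $o(1)$ tends to zero as $k\to\infty$, uniformly in $t\ge0$.

\begin{lem}\label{upper}
$\displaystyle\limsup_{T\to\infty}\frac1T\int_0^Tm_k\le(1+o(1))\,\sigma_{n-1}\,\delta$.
\end{lem}

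\begin{proof}
Apply Lemma \ref{split} in the balls $B_{2^j}$, $j\ge0$. By its last assertion, the splittings in consecutive balls agree. So $\Omega(u_k)$ has exactly two components $\Omega^\pm$. Let $v^\pm=v_k\mathbf 1_{\Omega^\pm}$. For each sign define
$$\psi(t,\xi)=e^{-t}v^\pm(e^t\xi),\qquad y(t)=\|\psi(t,\cdot)\|_{L^2(\Sph^{n-1})},\qquad z=y'/y,$$
and let $a^\pm(t)$ be the measure of $\{\psi(t,\cdot)>0\}$. Write $\sigma=\sigma_{n-1}$. By hypothesis,
$$y^2=\frac\sigma{2n}+o(1),\qquad z=o(1),\qquad a^\pm=\frac\sigma2+o(1).$$

The function $v^\pm$ is Lipschitz and $|v^\pm\Delta v_k|\le C\delta$. Hence $\frac12\Delta (v^\pm)^2=|\nabla v^\pm|^2+v^\pm\Delta v_k$ in the sense of distributions. Integrating over spheres, we find that $y\in C^{1,1}$ and
$$\tfrac12(y^2)''+\tfrac n2(y^2)'+(n-1)y^2=\int_{\Sph^{n-1}}\Big(\psi_t^2+|\nabla_\xi\psi|^2+(v^\pm\Delta v_k)(e^t\xi)\Big).$$
The first term on the right is at least $(y')^2$. By Lemma \ref{int} and dominated convergence, the last one equals $-(\sigma/2+o(1))\delta$.

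Let $\alpha(a)$ be the degree of the positive homogeneous harmonic function in the cone over a spherical cap of measure $a$, vanishing on its boundary. By the Faber--Krahn inequality on the sphere, with $\alpha=\alpha(a^\pm)$,
$$z'+z(z+n)\ge\alpha(\alpha+n-2)-(n-1)-(n+o(1))\delta .$$
The right side equals $\kappa(\kappa+n)$, with $\kappa=\alpha-1-(1+o(1))\delta$. By convexity $z'\ge(n+2z)(\kappa-z)$. In other words,
\begin{equation}\label{mono}
\frac d{dt}\Big(\log y+\frac12\log(n+2z)\Big)\ge\alpha(a^\pm)-1-(1+o(1))\delta .
\end{equation}

Write $a^\pm=\sigma/2\pm b-m_k/2$. The Friedland--Hayman inequality \cite{FH} gives $\alpha(\sigma/2+b)+\alpha(\sigma/2-b)\ge2$. Hadamard's formula gives $\alpha'(\sigma/2)=-2/\sigma$. Therefore
$$\alpha(a^+)+\alpha(a^-)\ge2+(2/\sigma-o(1))\,m_k .$$
Add \eqref{mono} for the two signs and integrate over $[0,T]$. The expression under the derivative is bounded, and the lemma follows.
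\end{proof}

Let
$$\Lambda_n=2\,\Gamma\Big(\frac n4\Big)^2\Gamma\Big(\frac{n-2}4\Big)^{-2}.$$
This is the best constant in the trace Hardy inequality \cite{H},
$$\int_{\{x_n>0\}}|\nabla\eta|^2\ge\Lambda_n\int_{\R^{n-1}}\frac{\eta(x',0)^2}{|x'|}\,dx' .$$
It is approached by nonnegative functions in $C_c^\infty(\R^n\setminus\{0\})$ which are radial in $x'$ and even in $x_n$.

\begin{lem}\label{lower}
$\displaystyle\liminf_{T\to\infty}\frac1T\int_0^Tm_k\ge(1-o(1))\,\frac{2\sigma_{n-2}}{\Lambda_n}\,\delta$.
\end{lem}

\begin{proof}
Write $\Lambda=\Lambda_n$ and fix $\eps>0$. Choose $\eta$ as above, with trace $\eta_0(|x'|)$, such that
$$\int_{\R^{n-1}}\frac{\eta_0^2}{|x'|}=\sigma_{n-2},\qquad \int_{\R^n}|\nabla\eta|^2\le2(\Lambda+\eps)\sigma_{n-2}.$$
Then $\chi(t)=\eta_0(e^t)^2e^{(n-2)t}$ has compact support and integral $1$. It suffices to show that for every sequence $t_k\ge0$,
\begin{equation}\label{goal}
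\liminf_{k\to\infty}\frac{\Lambda^2}\delta\int\chi(t-t_k)\,m_k(t)\,dt\ge2(\Lambda-\eps)\sigma_{n-2}.
\end{equation}
Indeed, the bound is then uniform over all translates of $\chi$, and we can average over them.

After a rescaling and a rotation, $t_k=0$ and $v_k\to|x_n|$. Let $\mu_k$ be the measure with density
$$\eta(x)\int K(x-y)\eta(y)A_{u_k}(x,y)\,dy+\frac{\Lambda^2}\delta\,\frac{\eta_0(|x|)^2}{|x|^2}\,\mathbf 1_{\{u_k=0\}}(x).$$
Its mass is $\cE(u_k,\eta)+\Lambda^2\delta^{-1}\int\chi m_k$. In view of \eqref{en}, the bound \eqref{goal} follows from
\begin{equation}\label{mass}
\liminf_{k\to\infty}\mu_k(\R^n)\ge4\Lambda\sigma_{n-2}.
\end{equation}

Fix $M\gg\ell\gg1$. By Fubini's theorem $\mu_k(\R^n)=\int_{\R^{n-1}}\Xi_k$, where
$$\Xi_k(x')=\int_\R\frac{\mu_k\big(B_{M\delta}(x',t)\big)}{|B_{M\delta}|}\,dt .$$
Fix $x'\neq0$ and a subsequence realizing $\liminf\Xi_k(x')$. By Lemma \ref{split}, the vertical line through $x'$ contains points $z_k\in F(u_k)$ with $z_k\to(x',0)$. Rescale by $\delta$ about $z_k$. By Proposition \ref{limits} we may assume that the limit is $(x\cdot e)_++(-x\cdot e-h)_+$, for some unit vector $e$ and $h\in[0,\infty]$.

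For this profile $A=2$ when the two points lie in opposite components. Consider the rescaled measures $\delta^{1-n}\mu_k(z_k+\delta\,\cdot)$. By \eqref{ker} and Fatou's lemma, the lower limit of their densities is at least $\eta_0(|x'|)^2g(x\cdot e)$, where, with $a=\Lambda/|x'|$,
$$g(\tau)=\begin{cases}2(\tau+h)^{-2},&\tau>0,\\ a^2,&-h<\tau<0,\\ 2\tau^{-2},&\tau<-h.\end{cases}$$
The integral of $g$ over $(-\ell,\ell)$ is at least $4/h+a^2h-4/\ell$ if $h\le\ell$, and at least $a^2\ell$ if $h>\ell$. In both cases it is at least $4a-4/\ell$.

For $|\tau|\le\ell$, the hyperplane $\{x\cdot e=\tau\}$ meets $B_M(te_n)$ in a disc of squared radius at least $M^2-(|t|+\ell)^2$. Integrating in $\tau$ and $t$, we get
$$\liminf_{k\to\infty}\Xi_k(x')\ge\Big(1-\frac{C\ell}M\Big)\,\eta_0(|x'|)^2\Big(\frac{4\Lambda}{|x'|}-\frac4\ell\Big).$$
Apply Fatou's lemma in $x'$. Letting $M\to\infty$ and then $\ell\to\infty$ gives \eqref{mass}.
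\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
The two lemmas give $2\sigma_{n-2}/\sigma_{n-1}\le\Lambda_n$. The values are
$$\begin{array}{c|ccccc}
n&3&4&5&6&7\\ \hline
2\sigma_{n-2}/\sigma_{n-1}&1&4/\pi&3/2&16/(3\pi)&15/8\\
\Lambda_n&0.22\ldots&2/\pi&1.09\ldots&\pi/2&2.05\ldots
\end{array}$$
So the inequality fails for $3\le n\le6$. For $n=6$ this is the fact that $32>3\pi^2$.
\end{proof}

\section{The flatness theorem}

\begin{proof}[Proof of Theorem \ref{T1}]
By Proposition \ref{stab}, it is enough to prove that for $s$ near $1$ the class $\cS_s$ contains only half-space solutions. Suppose that $u_k\in\cS_s$ are not half-space solutions. Translate so that $0\in F(u_k)$, and so that $0$ is the vertex in the case of cones.

Let $\eps_k(R)$ be the least $\eps$ such that, for some unit vector $e$,
$$(x\cdot e-\eps R)_+\le v_k\le(x\cdot e+\eps R)_+\quad\text{in }B_R .$$
Put $\eps_k=\sup_{R>0}\eps_k(R)>0$.

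\smallskip
\textbf{Step 1.} We show that $\eps_k\to0$. Otherwise, by Proposition \ref{limits}, there are $R_k$ such that $v_k(R_kx)/R_k$ tends to a rotation of $P_h$ with $h\le1$. Let $\theta_k(R)$ be the fraction of $B_R$ on which $u_k=0$.

For a profile with $0<h<\infty$, this fraction equals $1/2$ for $R\le h$ and then decreases strictly to $0$. For $h=0$ it is $0$, and for $h=\infty$ it is $1/2$. By Proposition \ref{limits} and compactness, for large $k$ and all $R$ the inequality $\theta_k(R)\le1/4$ implies $\theta_k\le1/4$ on $[2R,4R]$.

Hence $\theta_k(R)\le1/4$ for all $R\ge CR_k$. A limit taken at scales larger than $kR_k$ then has fraction at most $1/4$ in every ball $B_R$, so it is a rotation of $P_0$. After a rescaling by $kR_k$, this contradicts Proposition \ref{two}.

\smallskip
\textbf{Step 2.} Rescale so that $\eps_k(1)\ge\eps_k/2$, and rotate so that the corresponding direction is $e_n$. The directions at scales $2^j$ and $2^{j+1}$ differ by at most $C\eps_k$. Thus
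$$(x_n-\eps_k\omega)_+\le v_k\le(x_n+\eps_k\omega)_+\quad\text{in }\R^n,\qquad\omega=C(1+|x|)^{5/4}.$$
We apply Proposition \ref{linear} with $V_k=x_n$, $H=0$ and $w_k=u_k$.

The even reflections of $\overline\psi$ and $\underline\psi$ across $\{x_n=0\}$ are respectively subharmonic and superharmonic in $G$. By interior estimates for the $s$-harmonic functions $(u_k-(x_n)_+^s)/\eps_k$, we may assume that they agree off this hyperplane. They therefore coincide with a single harmonic function, which extends across the origin and is bounded by $\omega$. By Liouville's theorem it equals $a+p\cdot x'$.

It follows that in $B_1$ the function $v_k$ lies between
$$\big(x_n+\eps_k(a+p\cdot x')\pm o(\eps_k)\big)_+ ,$$
and $a=0$ since $0\in F(u_k)$. For cones we first obtain this in an annulus, and both conclusions then follow from homogeneity. As $|e_n+\eps_kp|=1+O(\eps_k^2)$, we get $\eps_k(1)=o(\eps_k)$, a contradiction.
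\end{proof}

\section{The singular cone}

Let $n=7$. Let $U$ be the axially symmetric homogeneous solution of \eqref{AC}, with positivity set $\Omega=\{|x_7|<\vartheta_1|x'|\}$. Put $V=U$ in $\Omega$ and $V=-\dist(\cdot,\Omega)$ outside. We write $f\prec g$ if $f<g$ on $\overline{\{f>0\}}$. We use three known facts about $U$.

\begin{enumerate}
\item[(a)] De Silva and Jerison \cite{DJ} proved that $U$ is a minimizer by constructing a nonzero subsolution $Z^-$ and a supersolution $Z^+$ of \eqref{AC} in $\R^7$. They have strict free boundary inequalities and satisfy $Z^-\prec U\prec Z^+$.

\item[(b)] $U$ is strictly stable, see \cite{FTW}. That is, \eqref{lin} has two solutions $|x|^{-\gamma_\pm}\phi(x/|x|)$, with $\phi>0$ on $\overline\Omega\cap\Sph^6$ and $0<\gamma_-<5/2<\gamma_+$.

\item[(c)] By \cite[Theorem 1.1]{DJS} and its proof, there are classical entire solutions $U^-\prec U\prec U^+$. The dilations $U_t^\pm=tU^\pm(\cdot/t)$ are monotone in $t$. As $t\to0$ they converge to $U=U_0^\pm$, smoothly up to the free boundary away from the origin. At infinity, $|U^\pm-U|$ and the displacement of the free boundary are comparable either to $|x|^{-\gamma_-}$ or to $|x|^{-\gamma_+}$.
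\end{enumerate}

For $\gamma_-<\gamma<\gamma_+$ and small $\tau>0$, the function $\Phi_\gamma=|x|^{-\gamma}(\phi-\tau U/|x|)$ satisfies
\begin{equation}\label{Phi}
\Phi_\gamma>0,\ \ \Delta\Phi_\gamma<0\ \text{ in }\overline\Omega\setminus\{0\},\qquad \p_\nu\Phi_\gamma+H\Phi_\gamma<0\ \text{ on }\p\Omega\setminus\{0\}.
\end{equation}
We extend it smoothly to a conical neighborhood of $\overline\Omega\setminus\{0\}$. We first check that $U$ is strictly minimizing, in the sense of Hardt and Simon \cite{HS}.

\begin{lem}\label{slow}
The rate in \textup{(c)} is $\gamma_-$ on both sides. Consequently,
$$U^+\ge\big(V+c(1+|x|)^{-\gamma_-}\big)_+,\qquad U^-\le\big(V-c(1+|x|)^{-\gamma_-}\big)_+\quad\text{in }\R^7 .$$
\end{lem}

\begin{proof}
Suppose that $U^+$ has the rate $\gamma_+$. Let $t_0\ge0$ be maximal with $U^+_{t_0}\le Z^+$. Since $Z^+$ is strict, the strong maximum principle gives $U_{t_0}^+\prec Z^+$.

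Let $\Phi=\Phi_{5/2}$. If $R$ is large, then for $t\le t_0+1$ and $0<\eps\le1$ the function $f_t=(U_t^+-\eps\Phi)_+$ is a strict subsolution of \eqref{AC} in $\{|x|\ge R\}$. This follows from \eqref{Phi}, because on its free boundary
$$|\nabla f_t|=1-\eps\big(\p_\nu\Phi+H\Phi+o(|x|^{-7/2})\big).$$
Choose $t_1\in(t_0,t_0+1)$ with $U_{t_1}^+\prec Z^+$ in $\overline B_R$. Fix $\eps$ and let $t$ increase from $t_0$ to $t_1$. We have $f_t\prec Z^+$ for $t=t_0$, and always on $\p B_R$. We also have it near infinity, where $f_t\prec U$ because $\gamma_+>5/2$. So no first contact can occur. Letting $\eps\to0$ gives $U^+_{t_1}\le Z^+$, a contradiction.

For $U^-$, extend $U^-_t$ analytically across its free boundary and compare $(U_t^-+\eps\Phi)_+$ with $Z^-$ in the same way.
\end{proof}

Let $s=s_k\to1$ and $U_k=U_s$. Put $V_k=U_k^{1/s}$ in $\Omega(U_k)$, and $V_k=-\dist(\cdot,\Omega(U_k))$ outside.

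\begin{lem}\label{conv}
$V_k\to V$ locally uniformly, and in $C^1$ near each point of $\overline\Omega\setminus\{0\}$.
\end{lem}

\begin{proof}
In a fixed smooth cone, the degree of the positive homogeneous $s$-harmonic function tends, as $s\to1$, to the minimum of $2$ and the classical degree \cite{TTV}. These degrees are monotone in the aperture, the classical one strictly. Hence $\vartheta_s\to\vartheta_1$.

Let $x_k\in\Omega(U_k)$, with $|x_k|=1$ and $d_k(x_k)\to0$. Rescale by $d_k(x_k)$ about the nearest free boundary point. By Lemma \ref{int} the limit is Lipschitz, harmonic in a half-space and zero outside. So it is $\alpha(x\cdot e)_+$, and $\alpha=1$ by Lemma \ref{visc}. Thus $\nabla V_k(x_k)-\nabla d_k(x_k)\to0$.

Together with Lemma \ref{int}, this gives $C^1$ convergence along subsequences. The limit is $1$-homogeneous and harmonic in $\Omega$, and has zero values and unit normal derivative on $\p\Omega$. It is therefore $V$.
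\end{proof}

\begin{prop}\label{uniq}
Let $s$ be close to $1$ and let $w=U_s$ outside a ball. If $w$ is a subsolution in $\R^7$ with $w\ge U_s$, or a supersolution in $\R^7$ with $w\le U_s$, then $w=U_s$.
\end{prop}

\begin{proof}
Suppose that subsolutions $w_k\ge U_k$ contradict the statement. The maximum of $|x|^{5/2}(w_k^{1/s}-V_k)$ on $\overline{\Omega(w_k)}$ is positive and finite. After a rescaling it equals $1$. Hence
\begin{equation}\label{norm}
w_k^{1/s}\le V_k+|x|^{-5/2}\quad\text{on }\overline{\Omega(w_k)},
\end{equation}
with equality at some $x_k$. Since $w_k$ is $s$-subharmonic, the Poisson formula in $B_1$ gives $w_k\le C(1+|x|)^s$. In particular $|x_k|\ge c$.

\smallskip
\textbf{Case 1:} $|x_k|\to\infty$. Rescale by $|x_k|$ and apply Proposition \ref{linear} in $\R^7\setminus\{0\}$, with $\eps_k=|x_k|^{-7/2}$ and $\omega=|x|^{-5/2}$. Its hypotheses hold by Lemma \ref{conv}. We obtain a subsolution $\overline\psi\le|x|^{-5/2}$ of \eqref{lin} which equals $1$ at a point of the unit sphere.

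Take $\gamma_-<\gamma_1<5/2<\gamma_2<\gamma_+$. Then $\overline\psi/(\Phi_{\gamma_1}+\Phi_{\gamma_2})$ attains a positive maximum on $\overline\Omega\setminus\{0\}$. This contradicts \eqref{Phi}.

\smallskip
\textbf{Case 2:} $x_k\to x_*\neq0$. Let $\overline w$ and $\Gamma$ be as in Lemma \ref{visc}. Then $\overline w\le V+|x|^{-5/2}$ on $\Gamma$, with equality at $x_*\in\Gamma$, and $\overline w$ is locally bounded. We claim that
\begin{equation}\label{slide}
\overline w<U_t^+\ \text{ on }\Gamma\qquad\text{for all }t>0.
\end{equation}
By Lemma \ref{slow}, $U_t^+\ge V+ct(1+|x|/t)^{-\gamma_-}$. Since $\gamma_-<5/2$, the inequality in \eqref{slide} holds for large $t$. For $t$ bounded away from zero, it holds outside a fixed ball.

So if the claim fails, there is a largest $t$ with a contact point $x_0\in\Gamma$. For this $t$ we have $\overline w\le U_t^+$ and $\Gamma\subset\overline{\Omega(U_t^+)}$. The components of $\Omega(U_t^+)$ are unbounded, so the strong maximum principle gives $\overline w<U_t^+$ in them. Hence $x_0\in F(U_t^+)$.

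By Hopf's lemma, $\overline w\le U_t^+-g$ on $\Gamma$ near $x_0$, where $g$ is smooth, vanishes on $F(U_t^+)$, and has $0<\p_\nu g(x_0)<1$. This contradicts Lemma \ref{visc}(1) and proves \eqref{slide}.

Letting $t\to0$, we get $\Gamma\subset\overline\Omega$ and $\overline w\le V$ on $\Gamma$. This fails at $x_*$.

\smallskip
For supersolutions, normalize the maximum of $|x|^{5/2}(V_k-w_k^{1/s})$ on $\R^7$ to be $1$. In Case 1 use Proposition \ref{linear}(2). In Case 2 use Lemma \ref{visc}(2) and the second bound of Lemma \ref{slow} to get $U_t^-\prec\underline w$ for all $t>0$. Then $\underline w\ge V$, which fails at $x_*$.
\end{proof}

A minimizer need not solve \eqref{FB} on the fixed boundary. The next lemma, proved in the Appendix, deals with this.

\begin{lem}\label{bdry}
If $w$ minimizes $J$ in $B_1$ and $w=U_s$ outside $B_1$, then $\max(w,U_s)$ is a subsolution and $\min(w,U_s)$ is a supersolution in $\R^7$.
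\end{lem}

\begin{proof}[Proof of Theorem \ref{T2}]
A minimizer $w$ in $B_1$ with exterior data $U_s$ exists. By Lemma \ref{bdry} and Proposition \ref{uniq}, $w=U_s$. By scaling, $U_s$ minimizes in every ball.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By \cite{DSS,EKPSS} it suffices to show that $n_s^*=7$. Theorem \ref{T2} gives $n_s^*\le7$. In dimension $n_s^*\ge3$, dimension reduction shows that a non-flat minimizing cone is a classical solution away from its vertex. By Proposition \ref{stab} it belongs to $\cS_s$, and Section 6 gives $n_s^*\ge7$. The bound $n-7$ is attained by $U_s$, extended as a constant in the remaining variables.
\end{proof}

\section{Appendix}

Here $s$ is fixed and constants may depend on it.

\begin{proof}[Proof of Proposition \ref{stab}]
By Lemma \ref{int}, $|\nabla u|\le Cd^{-\delta}$ in $\Omega(u)$, so $\nabla u\in L^2_{loc}(G)$. The measure $-Lu\ge0$ has mass at most $CR^{n-s}$ in $B_R$ for large $R$. As $2s>1$, this gives $\int_{B_R}|\nabla u|\le CR^n$. So the integrals below converge at infinity. We write $p=\nabla u$, and a prime denotes evaluation at $y$ instead of $x$.

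\smallskip
\textbf{Step 1.} We compute the second variation along the flow of $Z\in C_c^\infty(G;\R^n)$. Since $u$ is critical, it equals the second variation along $x+tZ$.

Replace $K$ by $K_\eps=c_{n,s}(|y|^2+\eps^2)^{-(n+2s)/2}$, with operator $L_\eps$. Let $E_1(Z)$ and $E_2(Z)$ be the first two variations of the corresponding quadratic part of $J$. Changing variables moves the flow onto the kernel, and shows that they converge to those for $K$ as $\eps\to0$. With $f=Z\cdot p$ we have $E_1(Z)=2\int fL_\eps u$, and
\begin{align*}
E_2(Z)&=2\int fL_\eps f+2\int L_\eps u\;Z\cdot\nabla f\\
&=2\iint K_\eps\,(Z\cdot p)\,(Z-Z')\cdot p'-E_1(Z\dv Z).
\end{align*}
This is an integration by parts for smooth $u$, and the final formula extends by approximation. The second variation of the volume is also minus its first variation along $Z\dv Z$. By criticality these two terms cancel as $\eps\to0$.

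After symmetrization, the second variation of $J$ is therefore
$$Q(Z)=\iint K\Big[\big((Z-Z')\cdot p\big)\big((Z-Z')\cdot p'\big)-(Z\wedge Z')\cdot(p\wedge p')\Big],$$
provided this integral converges absolutely. Here $(a\wedge b)\cdot(p\wedge p')=(a\cdot p)(b\cdot p')-(b\cdot p)(a\cdot p')$.

\smallskip
\textbf{Step 2.} Let $u$ be stable with $C^{2,\alpha}$ free boundary. Then $u/d^s$ is $C^1$ up to the boundary \cite{AR}. So near $x_0\in F(u)\cap G$ we have $v=(x-x_0)\cdot\nu+O(|x-x_0|^2)$ in $\Omega(u)$. Interpolating with Lemma \ref{int}, we see that $\nabla v$ is locally $C^\beta$ up to the boundary for every $\beta<1$.

Fix $\beta\in(s,1)$. Since $p=sv^{-\delta}\nabla v$, the bracket in $Q$ is locally bounded in $\Omega(u)\times\Omega(u)$ by
\begin{equation}\label{dom}
C|x-y|^{2\beta}v(x)^{-\delta}v(y)^{-\delta},
\end{equation}
with $C$ controlled by the $C^\beta$ norm of $Z$. This is integrable against $K$. By approximation, $Q(Z)\ge0$ for $Z=\eta\nabla v/\max(|\nabla v|,\eps)$.

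For these fields the bound \eqref{dom} is uniform in $\eps$. Indeed, $Y=\nabla v/\max(|\nabla v|,\eps)$ satisfies $|Y-Y'|^2|\nabla v||\nabla v'|\le4|\nabla v-\nabla v'|^2$, and the same holds for the unit vector $\nabla v/|\nabla v|$. So we may take $Z=\eta p/|p|$. The bracket becomes $(\eta-\eta')^2p\cdot p'-2\eta\eta'A_u$, and \eqref{S} follows.

\smallskip
\textbf{Step 3.} Let $u$ be a minimizer. We use a version with many directions of the cut-and-paste argument of \cite{CSV}. For $e\in\Sph^{n-1}$, let $u_e$ be the composition of $u$ with the flow of $\eta e$ at time $t$. Give the sphere its probability measure $de$. Let $\tau\mapsto u^\tau(x)$, $0<\tau<1$, be the increasing rearrangement of $e\mapsto u_e(x)$.

The functions $u^\tau$ are competitors for $u$, and the mean volume of the positivity set is the same for the two families. By the rearrangement inequality,
$$D_t(x,y)=\int(u_e-u_e')^2\,de-\int_0^1\big(u^\tau-(u^\tau)'\big)^2d\tau\ge0 .$$
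Minimality and Step 1 give
\begin{align*}
\frac12\iint KD_t&\le\int\big(J(u_e)-J(u)\big)\,de=\frac{t^2}2\int Q(\eta e)\,de+o(t^2)\\
&=\frac{t^2}{2n}\iint K(\eta-\eta')^2p\cdot p'+o(t^2).
\end{align*}
Off $F(u)$ we have $u_e=u+t\eta\,p\cdot e+o(t)$. Hence $u^\tau=u+t\eta|p|\,q(\tau)+o(t)$, where $q$ is the rearrangement of a coordinate function. Thus $D_t/t^2\to\frac2n\eta\eta'A_u$ almost everywhere, and Fatou's lemma gives \eqref{S}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bdry}]
We use the following properties of a minimizer $w$ in a domain $D$ \cite{CRS,RW1,RW2}. It is continuous and $s$-subharmonic in $D$. It is both a subsolution and a supersolution in $D$. Finally, $\sup_{B_r(x)}w\ge cr^s$ whenever $x\in\overline{\Omega(w)}$ and $B_{2r}(x)\subset D$. In Steps 1 and 2, $D$ is a ball or a cube, and the exterior datum $g$ is continuous.

\smallskip
\textbf{Step 1.} We show that $w$ is continuous across $\p D$. It lies below the $s$-harmonic extension of $g$, which gives the upper bound.

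For $B_\rho(x)\subset D$ let $h_\rho\ge w$ be the $s$-harmonic replacement of $w$ in $B_\rho(x)$. By minimality $[h_\rho-w]^2_{H^s}\le C\rho^n$, so the mean of $h_\rho-w$ over $B_\rho(x)$ is at most $C\rho^s$. Averaging the Poisson formula over radii in $(\rho/4,\rho/2)$ gives $h_\rho(x)-h_{\rho/2}(x)\le C\rho^s$. Summing over dyadic radii, $w(x)\ge h_\rho(x)-C\rho^s$.

For $\rho=\dist(x,\p D)$, the Poisson kernel gives mass at least $c$ to $D^c$. So the lower limit $l$ of $w$ at $x_0\in\p D$ satisfies $l\ge cg(x_0)+(1-c)l$. Hence $l\ge g(x_0)$.

\smallskip
\textbf{Step 2.} Let $E$ be a ball or a cube with $w=0$ in $E\setminus D$. Let $w_1$ minimize $J$ in $E$ with exterior datum $w$. Then $\min(w,w_1)$ is a competitor for $w$. Since $J(\min)+J(\max)\le J(w)+J(w_1)$, the function $w_E=\max(w,w_1)\ge w$ is a minimizer in $E$.

Let $y\in\p D\cap\overline{\Omega(w)}$, with $g=0$ near $y$. Then $w$ is not $o(|x-y|^s)$. Otherwise the Poisson formula would give $\sup_E w_E=o(r^s)$ for $E=B_r(y)$, against nondegeneracy.

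We deduce that $w\le\varphi_+^s$ near $y$ is impossible if $\varphi\in C^2$, $\varphi(y)=0$, and $e=\nabla\varphi(y)\ne0$ is not parallel to a supporting normal of $D$ at $y$. Indeed, let $w_0$ be the upper half-relaxed limit of $r^{-s}w(y+rx)$ as $r\to0$. It is nonzero and $s$-subharmonic, it is at most $a(x\cdot e)_+^s$ for some $a$, and it vanishes on an open cone in $\{x\cdot e>0\}$. Apply Hopf's lemma to $a(x\cdot e)^s_+-w_0$ at large scales. This replaces $a$ by $(1-c)a$, with $c$ independent of $a$. Iterating, we get $w_0=0$, a contradiction.

\smallskip
\textbf{Step 3.} Now let $D=B_1$ and $g=U_s$. Let $x_0\in F(w)\cap\p B_1$, with $U_s=0$ near $x_0$. We show that the subsolution condition holds at $x_0$.

Suppose that $w\le\varphi_+^s$ near $x_0$, with $\nabla\varphi(x_0)=\alpha e$, $|e|=1$ and $0<\alpha<1$. Let $\varrho$ be the distance to a small ball in $\{\varphi<0\}$ which is tangent at $x_0$. Let $b=\beta(\varrho^s-\varrho^{3s/2})$, with $\alpha^s<\beta<1$. For small $\rho$ we have $w\prec b$ in $\overline B_\rho(x_0)\setminus\{x_0\}$.

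Put $b_t=b(\cdot+te)$ in $B_\rho(x_0)$ and $b_t=w$ outside. By the standard estimates for $L$ on powers of the distance \cite{RS}, we have $Lb_t>0$ in $\Omega(b_t)$ near $x_0$, uniformly for small $t\ge0$.

Let $E$ be a cube of small side $r$ centered at $x_0$, with no face orthogonal to $e$. Since $w_E\le Cr^s$ in $E$, we have $w_E\prec b_t$ in $\overline E$ for $t=C'r$. Decrease $t$. Because $x_0\in\overline{\Omega(w_E)}$ and $b_0(x_0)=0$, a first contact occurs for some $t\ge0$, at a point $y\in\overline E\cap\overline{\Omega(w_E)}$.

The point $y$ is not in $E$, since $Lb_t>0$ and $\beta<1$. So $y\in\p E$, where $w_E=w\prec b_t$. It follows that $w$ vanishes near $y$ and that $y\in F(b_t)$. The normal to $F(b_t)$ at $y$ is close to $e$, so it is not parallel to the normal of a face containing $y$. This contradicts Step 2 for the minimizer $w_E$ in $E$.

\smallskip
\textbf{Step 4.} The set $\Omega(U_s)$ neither contains a half-space nor is contained in one. So $U_s$ is a subsolution and a supersolution in all of $\R^7$, including the vertex.

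The conditions for $\min(w,U_s)$ follow from those for $U_s$ at points where $U_s\le w$. At the other points, which lie in $B_1$, they follow from those for $w$.

The conditions for $\max(w,U_s)$ follow from those for $U_s$ at points of $\overline{\Omega(U_s)}$ where $U_s\ge w$. The remaining points of the closure of its positivity set either lie in $B_1$, where we use the conditions for $w$, or are covered by Step 3.
\end{proof}

\end{document}
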